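\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hd}{\mathcal{H}^{d-1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\T}{\mathsf{T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator*{\argmin}{arg\,min}

\begin{document}

\title[Consistency of minimizing movements for partitions]{Consistency of the Almgren--Taylor--Wang scheme with multiphase mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

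\begin{abstract}
The implicit time discretization of Almgren, Taylor, and Wang extends to partitions with any number of phases, where it yields a global-in-time weak notion of multiphase mean curvature flow. It has remained open whether this weak evolution agrees with the classical one when the interfaces branch, even for networks in the plane.

We show that it does, in every dimension and for equal surface tensions. On any time interval on which a smooth solution with triple junctions exists, all discrete solutions converge to it as the time step $h$ tends to zero. The error in $L^1$ is $O(h^{1/2})$.

The proof monitors a relative entropy built from a gradient flow calibration. Comparing each minimizer with a transported copy of its predecessor reduces the stability of a time step to a pointwise minimization problem, and a null Lagrangian bounds the size of the discrete junction set. We need neither a comparison principle nor a hypothesis on the convergence of the energies.
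\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the variational time discretization
\begin{equation}\label{scheme}
\chi^n\in\argmin_{\chi}\bigg\{E[\chi]+\frac1{2h}\sum_{i=1}^N\int_{\R^d}|\chi_i-\chi_i^{n-1}|\,\dist(x,\partial A_i^{n-1})\dx\bigg\}
\end{equation}
in the limit of vanishing time step $h\to0$. Here $\chi=(\chi_1,\dots,\chi_N)$ lists the indicator functions of a partition of $\R^d$ into phases $A_1,\dots,A_N$, and $E[\chi]$ is the total area of its interfaces. We prove that the iterates converge to multiphase mean curvature flow, with the rate $O(h^{1/2})$, for as long as this flow has a smooth solution with triple junctions.

For two phases, \eqref{scheme} is the scheme of Almgren, Taylor, and Wang \cite{ATW} and of Luckhaus and Sturzenhecker \cite{LS}. Its limits are called flat flows or generalized minimizing movements. That they agree with smooth solutions was shown in \cite{ATW} by comparison with barriers. The comparison principle also links the scheme to viscosity solutions; see Chambolle \cite{Cha} and, for prescribed contact angles, Eto and Jang \cite{EJ}. The volume-preserving two-phase flow has no comparison principle. There, Julin and Niinikoski \cite{JN} obtained consistency by propagating a uniform ball condition.

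Much less is known for $N\geq3$. Minimizing movements of partitions were proposed by De~Giorgi \cite{DG}. They were constructed by Caraballo \cite{Car}, by Bellettini and Kholmatov \cite{BK}, and by Bellettini, Chambolle, and Kholmatov \cite{BCK}. The consistency results of \cite{BK} concern bounded phases at positive distance from each other, so that no junction is present. As far as we know, the limit of \eqref{scheme} has not been identified with the classical flow for general data with triple junctions in any dimension. Both two-phase tools fail for such data: the evolution preserves no ordering, and a phase satisfies no ball condition at a junction. For other approximations of the multiphase flow we refer to Laux and Otto \cite{LO}, whose result on thresholding assumes convergence of the energies, to Stuvard and Tonegawa \cite{ST}, and to Laux and Takasao \cite{LT}.

Our starting point is the work of Fischer and Marveggio \cite{FM} on the vectorial Allen--Cahn equation. They compare the approximate solution directly with the smooth flow by means of a relative entropy, which they build from the gradient flow calibrations of Fischer, Hensel, Laux, and Simon \cite{FHLS}; see also \cite{FLS}. A Gronwall argument then replaces both a linearized stability analysis and the assumption of energy convergence. We carry this idea over to \eqref{scheme}, using the relative entropy
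\begin{equation}\label{relent}
E[\chi|\xi]:=E[\chi]-\sum_{i=1}^N\int_{\R^d}\chi_i\,\nabla\cdot\xi_i\dx
\end{equation}
of \cite{FHLS}. The difference $\xi_{ij}=\xi_i-\xi_j$ extends the unit normal of the interface between the phases $i$ and $j$ of the smooth solution.

The scheme offers no evolution equation with which to differentiate \eqref{relent}. Moreover, its dissipation is not the square of a metric, and within distance $O(h)$ of a junction it does not approximate the $L^2$ norm of the normal velocity. Two observations deal with this. First, if we test minimality with the previous iterate, transported by the velocity field of the smooth solution, then the new iterate drops out of the estimate altogether. Second, the volume of the region within distance $O(h)$ of three phases is bounded linearly by the relative entropy, thanks to a null Lagrangian. As a result, we use no regularity theory for the junctions of minimizing clusters.

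\medskip
{\bf Notation.} Let $d\geq 2$ and $N\geq2$. A \emph{partition} is a tuple $\chi$ of indicator functions of sets $A_1,\dots,A_N\subset\R^d$ of finite perimeter such that $\sum_i\chi_i=1$ almost everywhere and $A_1,\dots,A_{N-1}$ are bounded. We write $S_{ij}=\partial^*A_i\cap\partial^*A_j$, and $\nu_{ij}$ is the unit normal on $S_{ij}$ pointing from $A_i$ to $A_j$. We set
\[
\mu=\sum_{i<j}\Hd|_{S_{ij}},\qquad E[\chi]=\mu(\R^d),\qquad K_i=\supp\chi_i,\qquad \Gamma=\bigcup_{i\neq j}K_i\cap K_j,
\]
and $\partial A_i=K_i\cap\bigcup_{j\ne i}K_j$. Recall that $\nabla\chi_i=-\sum_{j\neq i}\nu_{ij}\Hd|_{S_{ij}}$; see \cite[Chapter~29]{Mag}. The perimeter of $A$ in $U$ is $P(A;U)$. For a vector field $v$ we use the convention $(\nabla v)_{ab}=\partial_bv_a$. Constants $c,C>0$ may depend on the smooth solution and its calibration. They never depend on $h$, on $n$, or on the choice of minimizers.

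\section{Main results}

The minimum in \eqref{scheme} is taken over all partitions. It is attained \cite{BK}, though not necessarily at a single partition. An empty phase is at infinite distance from every point. It therefore stays empty, and we omit it from all sums and minima that involve distance functions. If only one phase is left, the scheme is stationary. A \emph{generalized minimizing movement} is a limit of $t\mapsto\chi^{\lfloor t/h\rfloor}$, in $L^1$ for each $t$, along a sequence $h\to0$.

We next specify the classical solutions. Let $Y\subset\R^2$ be the union of three half-lines which meet at the origin at angles of $120^\circ$. We call a partition \emph{regular} if near every point it is smoothly diffeomorphic to one of three models: a single phase, two phases separated by a hyperplane, or three distinct phases separated by $\R^{d-2}\times Y$.

\begin{definition}[Smooth solution]\label{def:smooth}
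Let $B\in C_c^\infty(\R^d\times[0,T];\R^d)$ have the flow $\Phi_t$, with $\Phi_0=\Id$. Let $\bar\chi(0)$ be a regular partition with nonempty phases, and put $\bar\chi(t)=\bar\chi(0)\circ\Phi_t^{-1}$. Denote by $\bar I_{ij}(t)=\supp\bar\chi_i(t)\cap\supp\bar\chi_j(t)$ the interfaces and by $\bar\nu_{ij}$ their unit normals, pointing from phase $i$ to phase $j$. We call $\bar\chi$ a \emph{smooth solution to multiphase mean curvature flow} on $[0,T]$ if for all distinct $i,j,k$ and all $t$
\begin{align}
B\cdot\bar\nu_{ij}&=-\operatorname{div}_{\bar I_{ij}}\bar\nu_{ij}&&\text{on }\bar I_{ij}(t),\label{mcf}\\
\bar\nu_{ij}+\bar\nu_{jk}+\bar\nu_{ki}&=0&&\text{on }\bar I_{ij}(t)\cap\bar I_{jk}(t).\label{herring}
\end{align}
\end{definition}

The field $B$ is only a means of parametrization. If the local charts of a family of regular partitions depend smoothly on time, one obtains $B$ by gluing their velocities with a partition of unity. For short-time existence of classical solutions, see \cite{BR,MNPS} for networks and \cite{DGK} for surface clusters. As usual, smoothness up to $t=0$ presupposes compatibility conditions on the initial data.

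\begin{theorem}\label{thm:main}
Let $d\geq2$ and $N\geq2$, and let $\bar\chi$ be a smooth solution to multiphase mean curvature flow on $[0,T]$. There exist $h_0,C>0$ with the following property. Let $0<h\leq h_0$, and let $(\chi^n)_n$ be any solution of \eqref{scheme} with $\chi^0=\bar\chi(0)$. Then for all $n$ with $t_n:=nh\leq T$,
\begin{equation}\label{mainest}
\sum_{i=1}^N\|\chi_i^n-\bar\chi_i(t_n)\|_{L^1(\R^d)}+\big|E[\chi^n]-E[\bar\chi(t_n)]\big|\leq Ch^{1/2}.
\end{equation}
If $d=2$, the Hausdorff distance between the networks of $\chi^n$ and $\bar\chi(t_n)$ is at most $Ch^{1/4}$.

In particular, every generalized minimizing movement starting from $\bar\chi(0)$ coincides with $\bar\chi$ on $[0,T]$.
\end{theorem}

Note that the convergence of the energies, which is a hypothesis in \cite{LS,LO}, is part of the conclusion. The time $T$ may be any time before the first singularity of the smooth flow. We do not treat unequal surface tensions or points at which four or more phases meet, and we do not claim that the rates are optimal.

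The proof requires a calibration of the smooth solution. Set
\[
\rho_{ij}(x,t):=\min\{\dist(x,\bar I_{ij}(t)),1\},\qquad D_t:=\partial_t+B\cdot\nabla .
\]
The function $\rho_{ij}$ is Lipschitz in $(x,t)$. It equals $1$ if $\bar I_{ij}$ is empty.

\begin{definition}[Gradient flow calibration]\label{def:cal}
Vector fields $\xi_1,\dots,\xi_N\in C_c^1(\R^d\times[0,T];\R^d)$ form a \emph{gradient flow calibration} of $\bar\chi$ if the differences $\xi_{ij}=\xi_i-\xi_j$, $i\neq j$, satisfy
\begin{subequations}
\begin{align}
\xi_{ij}=\bar\nu_{ij}\ \text{ on }\bar I_{ij},\qquad|\xi_{ij}|&\leq1-c\rho_{ij}^2,\label{cal1}\\
\big|D_t\xi_{ij}+(\nabla B)^\T\xi_{ij}-(\xi_{ij}\cdot\nabla B\,\xi_{ij})\xi_{ij}\big|&\leq C\rho_{ij},\label{cal2}\\
|\xi_{ij}\cdot D_t\xi_{ij}|&\leq C\rho_{ij}^2,\label{cal3}\\
|B\cdot\xi_{ij}+\nabla\cdot\xi_{ij}|&\leq C\rho_{ij}.\label{cal4}
\end{align}
\end{subequations}
\end{definition}

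This is the notion of \cite{FHLS}, except that \eqref{cal2} leaves the component along $\xi_{ij}$ free. Calibrations were constructed in \cite{FHLS} for planar networks, and by Hensel and Laux \cite{HL} for double bubbles in $\R^3$. The relaxed condition and the smoothness of $\bar\chi$ allow a short construction in all dimensions.

\begin{proposition}\label{prop:cal}
Every smooth solution to multiphase mean curvature flow admits a gradient flow calibration.
\end{proposition}

\section{Strategy of the proof}

We fix a smooth solution $\bar\chi$ and a calibration $\xi$. By the divergence theorem, the relative entropy \eqref{relent} at time $t$ is
\[
E[\chi|\xi(t)]=\int q\dd\mu,\qquad\text{where }q:=1-\xi_{ij}(\cdot,t)\cdot\nu_{ij}\ \text{ on }S_{ij}.
\]
For every unit vector $\nu$ we have $1-|\xi_{ij}|\leq1-\xi_{ij}\cdot\nu$. Hence \eqref{cal1} gives the coercivity estimate
\begin{equation}\label{coer}
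|\nu-\xi_{ij}|^2+|\xi_{ij}\cdot(\nu-\xi_{ij})|+\rho_{ij}^2\leq C(1-\xi_{ij}\cdot\nu).
\end{equation}

The signed distance functions of a partition are $s_i:=\dist(\cdot,K_i)-\dist(\cdot,\bigcup_{j\neq i}K_j)$. They are $1$-Lipschitz and satisfy
\begin{equation}\label{sdist}
|s_i|=\dist(\cdot,\partial A_i),\quad s_i^+=\dist(\cdot,K_i),\quad \min_is_i\leq0,\quad s_i+s_j\geq0\ \ (i\neq j).
\end{equation}
If $s_i$ refers to $\chi^{n-1}$, the integrand in \eqref{scheme} equals $(\chi_i-\chi_i^{n-1})s_i$. Minimality thus means that
\begin{equation}\label{minimal}
E[\chi^n]\leq E[\chi']+\frac1{2h}\sum_i\int(\chi_i'-\chi_i^n)s_i\dx\qquad\text{for all partitions }\chi'.
\end{equation}
In particular, $E[\chi^n]\leq E[\chi^{n-1}]\leq E[\chi^0]$.

As in \cite{FHLS,FM}, we complement the relative entropy by a weighted volume error. Let $\bar s_i$ be the signed distance functions of $\bar\chi(0)$, and set $\vartheta_i(\cdot,t):=\max\{-1,\min\{1,\bar s_i\circ\Phi_t^{-1}\}\}$. Since the maps $\Phi_t$ are uniformly bi-Lipschitz,
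\begin{equation}\label{weights}
c\min\{\dist(\cdot,\partial\bar A_i(t)),1\}\leq|\vartheta_i(\cdot,t)|\leq C\rho_{ij}(\cdot,t)\qquad\text{for all }j\neq i,
\end{equation}
where $\bar A_i(t)$ are the phases of $\bar\chi(t)$. We define
\begin{align*}
F[\chi,t]&:=\sum_i\int(\chi_i-\bar\chi_i(t))\,\vartheta_i(\cdot,t)\dx=\sum_i\int|\chi_i-\bar\chi_i(t)|\,|\vartheta_i(\cdot,t)|\dx,\\
\cE[\chi,t]&:=E[\chi|\xi(t)]+F[\chi,t].
\end{align*}
Note that $\cE[\bar\chi(t),t]=0$. Theorem~\ref{thm:main} will follow from a discrete Gronwall estimate for $\cE$.

\begin{theorem}[Discrete relative entropy inequality]\label{thm:step}
There exist $h_0,C>0$ such that, for $h\leq h_0$, every solution of \eqref{scheme} with $\chi^0=\bar\chi(0)$ satisfies $\cE[\chi^1,t_1]\leq Ch$ and
\[
\cE[\chi^n,t_n]\leq(1+Ch)\,\cE[\chi^{n-1},t_{n-1}]+Ch^2\qquad\text{for }2\leq n\leq T/h.
\]
\end{theorem}

We give the central computation at once. Let $\Psi:=\Phi_{t_n}\circ\Phi_{t_{n-1}}^{-1}$ and $\tilde\chi:=\chi^{n-1}\circ\Psi^{-1}$. With the signed distance functions $s_i$ of $\chi^{n-1}$, put
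\[
f_i:=(\vartheta_i-\nabla\cdot\xi_i)(\cdot,t_n),\qquad g_i:=\frac{s_i}{2h}-f_i,\qquad G:=\sum_i\tilde\chi_ig_i-\min_kg_k\geq0.
\]
The definition of $\cE$ and \eqref{minimal} with $\chi'=\tilde\chi$ yield
\begin{align}
\cE[\chi^n,t_n]-\cE[\tilde\chi,t_n]&=E[\chi^n]-E[\tilde\chi]+\sum_i\int(\chi_i^n-\tilde\chi_i)f_i\dx\notag\\
&\leq\sum_i\int(\tilde\chi_i-\chi_i^n)g_i\dx\leq\int G\dx.\label{key}
\end{align}
The right-hand side does not involve $\chi^n$. It measures how far the transported partition is from selecting, at each point, the phase with the smallest $g_i$. Two tasks remain. The first is to control the effect of the transport, which is a Lagrangian form of a computation in \cite{FHLS}.

\begin{lemma}\label{lem:transport}
For every partition $\chi$ and all $0\leq t\leq t'\leq T$ we have
\[
\cE[\chi\circ\Phi_t\circ\Phi_{t'}^{-1},t']\leq e^{C(t'-t)}\cE[\chi,t].
\]
\end{lemma}

The second task is to estimate $\int G\dx$. This takes place at the length scale $h$, whereas the minimizers behave like area minimizers up to the much larger scale $\sqrt h$. We call a set $A$ a \emph{$\Lambda$-minimizer} in an open set $U$ if $P(A;U)\leq P(A';U)+\Lambda|A\triangle A'|$ whenever $A\triangle A'\Subset U$.

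\begin{proposition}\label{prop:reg}
There exist $c_0,C_0>0$, depending only on $d$ and $N$, such that every minimizer in \eqref{scheme} has the following properties for $0<r\leq c_0\sqrt h$.
\begin{enumerate}
\item[(i)] $|A_i\cap B_r(x)|\geq c_0r^d$ for all $x\in K_i$.
\item[(ii)] $\mu(B_r(x))\leq C_0r^{d-1}$ for all $x\in\R^d$, and $\mu(B_r(x))\geq c_0r^{d-1}$ for all $x\in\Gamma$.
\item[(iii)] If $B_r(x)$ meets exactly two supports $K_i$ and $K_j$, then $A_i$ is a $\Lambda$-minimizer in $B_r(x)$ with $\Lambda=C_0h^{-1/2}$.
\end{enumerate}
\end{proposition}

Where only two phases are present, we use the following consequence of the classical regularity theory.

\begin{lemma}\label{lem:flat}
There exist $\varepsilon_0,\kappa\in(0,1)$ and $C>0$, depending only on $d$, with the following property. Let $A$ be a $\Lambda$-minimizer in $B_R(y)$ with outer normal $\nu_A$, let $y\in\supp|\nabla\chi_A|$, and let $\nu_0$ be a unit vector. If
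\[
\beta:=\bigg(R^{1-d}\int_{\partial^*A\cap B_R(y)}|\nu_A-\nu_0|^2\dd\Hd+(\Lambda R)^2\bigg)^{1/2}\leq\varepsilon_0,
\]
then, within $B_{\kappa R}(y)$ and up to null sets,
\[
\{(x-y)\cdot\nu_0<-C\beta R\}\subset A\subset\{(x-y)\cdot\nu_0\leq C\beta R\}.
\]
\end{lemma}

Near three phases, $G$ may be of order one. The next coercivity property of the relative entropy shows that this region is small.

\begin{proposition}[Size of the junction set]\label{prop:junction}
Let $\lambda\geq1$. There exist $h_0,C>0$, depending also on $\lambda$, such that the following holds for $h\leq h_0$. Let $\chi$ be a minimizer in \eqref{scheme} with $E[\chi]\leq E[\bar\chi(0)]$. Let $\mathcal J_\lambda$ be the set of all $x$ for which $B_{\lambda h}(x)$ meets at least three of the supports $K_i$. Then for all $t\in[0,T]$
\[
|\mathcal J_\lambda|\leq Ch\big(h+E[\chi|\xi(t)]\big).
\]
\end{proposition}

\section{The relative entropy argument}

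\subsection{The discrete Gronwall inequality}

We first derive Theorem~\ref{thm:step} from the other statements of the previous section.

\begin{proof}[Proof of Theorem~\ref{thm:step}]
Write $\chi=\chi^{n-1}$. The symbols $K_i$, $\Gamma$, $S_{ij}$, $\mu$, and $s_i$ refer to this partition, and $q$ is evaluated at time $t_{n-1}$. If $\chi$ has only one nonempty phase, then $\chi^n=\tilde\chi$ and Lemma~\ref{lem:transport} suffices. Otherwise, by \eqref{key} and Lemma~\ref{lem:transport}, it is enough to prove that $\int G\dx\leq Ch$ for $n=1$, and that
\begin{equation}\label{goal}
\int G\dx\leq Ch\big(h+E[\chi|\xi(t_{n-1})]\big)\qquad\text{for }n\geq2.
\end{equation}

\emph{Step 1: Localization.} Let $L\geq1$ be an upper bound for $|B|$ and for all $|\vartheta_i-\nabla\cdot\xi_i|$. Then $|\Psi^{-1}(x)-x|\leq Lh$. For almost every $x$ there is exactly one index $\iota=\iota(x)$ with $\tilde\chi_\iota(x)=1$, and $\Psi^{-1}(x)\in K_\iota$. By \eqref{sdist}, we have $s_\iota(x)\leq Lh$ and $s_k(x)\geq-Lh$ for $k\neq\iota$. Consequently,
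\begin{equation}\label{crude}
G\leq3L,\qquad\text{and}\qquad g_k(x)\leq g_\iota(x)\ \text{ implies }\ \dist(x,K_k)\leq5Lh.
\end{equation}
If $\dist(x,\Gamma)>2Lh$, the connected set $\overline{B_{2Lh}(x)}$ meets only one support, which must be $K_\iota$. Then $s_\iota(x)\leq-2Lh$ and $s_k(x)\geq2Lh$ for $k\neq\iota$, so that $G(x)=0$.

For $n=1$ the partition $\chi$ is regular. The $2Lh$-neighborhood of $\Gamma$ then has volume at most $Ch$, and the claim follows. From now on let $n\geq2$, so that Proposition~\ref{prop:reg} applies to $\chi$.

\emph{Step 2: Covering.} Put $r:=3Lh$ and $R:=3r/\kappa$, with $\kappa$ from Lemma~\ref{lem:flat}. We take $h_0$ so small that $R\leq c_0\sqrt h$. Let $\mathcal Y$ be a maximal subset of $\Gamma$ whose points have mutual distance at least $Lh$. By Step~1, $G$ vanishes outside the balls $B_r(y)$, $y\in\mathcal Y$. The balls $B_R(y)$ have bounded overlap, and Proposition~\ref{prop:reg}(ii) gives $\#\mathcal Y\leq Ch^{1-d}$.

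If $B_R(y)$ meets three or more supports, then $B_r(y)\subset\mathcal J_\lambda$ with $\lambda=2R/h=18L/\kappa$. By \eqref{crude} and Proposition~\ref{prop:junction}, the integral of $G$ over the union of these balls is bounded by the right-hand side of \eqref{goal}. For each remaining $y\in\mathcal Y$ we will show that
\begin{equation}\label{local}
\int_{B_r(y)}G\dx\leq Ch^d(X+h),\qquad\text{where }X:=R^{1-d}\int_{B_R(y)}q\dd\mu.
\end{equation}
Summing \eqref{local} over $y$ then gives \eqref{goal}.

\emph{Step 3: Flatness in a ball with two phases.} Suppose that $B_R(y)$ meets only $K_i$ and $K_j$, so that $y\in K_i\cap K_j$. Let $\varepsilon_1>0$ be a small constant, to be fixed in this step. If $X>\varepsilon_1$, then \eqref{local} follows from $G\leq3L$. We therefore assume $X\leq\varepsilon_1$ and set $\omega:=(X+h)^{1/2}$.

By the lower bound in Proposition~\ref{prop:reg}(ii), there is a point $y^*\in S_{ij}\cap B_R(y)$ with $q(y^*)\leq CX$. Let $\nu_0:=\nu_{ij}(y^*)$. From \eqref{coer} and the Lipschitz continuity of $\xi_{ij}$ and $\rho_{ij}$ we obtain
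\begin{equation}\label{frozen}
|\xi_{ij}-\nu_0|+\rho_{ij}\leq C\omega\qquad\text{on }B_R(y)\times[t_{n-1},t_n].
\end{equation}
We combine this with \eqref{coer}, with the upper bound in Proposition~\ref{prop:reg}(ii), and with $(\Lambda R)^2\leq Ch$. This shows that the quantity $\beta$ of Lemma~\ref{lem:flat}, formed with $A=A_i$, is at most $C\omega$. The constants so far do not depend on $\varepsilon_1$. For small $\varepsilon_1$ and $h_0$ the lemma thus applies. Writing $z(x):=(x-y)\cdot\nu_0$, we get
\begin{equation}\label{slab}
z\leq C_1\omega h\ \text{ on }K_i\cap B_{3r}(y),\qquad z\geq-C_1\omega h\ \text{ on }K_j\cap B_{3r}(y).
\end{equation}
We decrease $\varepsilon_1$ and $h_0$ so that also $C_1\omega h\leq r$.

\emph{Step 4: Proof of \eqref{local}.} Let $x\in B_r(y)$. The points of $K_i$ nearest to $x$ lie in $B_{2r}(y)$. The point $x-(z(x)+C_1\omega h)^+\nu_0$ also lies in $B_{2r}(y)$, and it belongs to $K_i$ by \eqref{slab}. Hence
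\[
(z(x)-C_1\omega h)^+\leq\dist(x,K_i)\leq(z(x)+C_1\omega h)^+.
\]
The same holds for $K_j$ with $-z$ in place of $z$. All other supports have distance at least $2r$ from $x$. It follows that
\[
s_i(x)=-s_j(x)=z(x)+O(\omega h).
\]
Let $V:=B(y,t_{n-1})\cdot\nu_0$ and $\ell(x):=z(x)-hV$. By \eqref{cal4}, \eqref{weights}, and \eqref{frozen}, we have $f_i(x)-f_j(x)=V+O(\omega)$. Since $B$ is Lipschitz, we also have $x-\Psi^{-1}(x)=hB(y,t_{n-1})+O(h^2)$. Therefore
\begin{equation}\label{match}
g_i(x)-g_j(x)=\frac{\ell(x)}h+O(\omega),\qquad z(\Psi^{-1}(x))=\ell(x)+O(h^2).
\end{equation}

By \eqref{crude}, both $\iota(x)$ and every index that minimizes $g_k(x)$ belong to $\{i,j\}$. Let $C_2$ be a large constant. If $\ell(x)<-C_2\omega h$, then \eqref{slab} and \eqref{match} give $\iota(x)=i$ and $g_i(x)<g_j(x)$, so that $G(x)=0$. The case $\ell(x)>C_2\omega h$ is symmetric. The remaining part of $B_r(y)$ has volume at most $C\omega h^d$, and there $G\leq|g_i-g_j|\leq C\omega$. Thus $\int_{B_r(y)}G\dx\leq C\omega^2h^d$, which is \eqref{local}.
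\end{proof}

\subsection{Transport of the relative entropy}

\begin{proof}[Proof of Lemma~\ref{lem:transport}]
For $\tau\in[t,t']$ let $\Psi_\tau:=\Phi_\tau\circ\Phi_t^{-1}$. Both $\bar\chi_i$ and $\vartheta_i$ are constant along the flow, and $\det\nabla\Psi_{t'}\leq e^{C(t'-t)}$. A change of variables therefore proves the estimate for $F$.

For the relative entropy, fix $y\in S_{ij}$ and put $\mathbf n(\tau):=\cof(\nabla\Psi_\tau(y))\,\nu_{ij}(y)$. Abbreviate $\nu=\mathbf n/|\mathbf n|$ and $\xi=\xi_{ij}(\Psi_\tau(y),\tau)$. The transformation rule for sets of finite perimeter \cite[Proposition~17.1]{Mag} gives
\[
E[\chi\circ\Psi_\tau^{-1}|\xi(\tau)]=\sum_{i<j}\int_{S_{ij}}|\mathbf n|(1-\xi\cdot\nu)\dd\Hd(y).
\]
From
\begin{equation}\label{cof}
\partial_\tau\mathbf n=(\nabla\cdot B)\mathbf n-(\nabla B)^\T\mathbf n
\end{equation}
we compute
\begin{align*}
\frac{\partial_\tau(|\mathbf n|-\xi\cdot\mathbf n)}{|\mathbf n|}
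&=(\nabla\cdot B)(1-\xi\cdot\nu)-(\nu-\xi)\cdot(\nabla B)^\T\nu-\nu\cdot D_t\xi\\
&=(\nabla\cdot B)(1-\xi\cdot\nu)-(\nu-\xi)\cdot(\nabla B)^\T(\nu-\xi)\\
&\qquad-(\nu-\xi)\cdot\big(D_t\xi+(\nabla B)^\T\xi\big)-\xi\cdot D_t\xi.
\end{align*}
By \eqref{cal2}, the third term is bounded by $C|\xi\cdot(\nu-\xi)|+C\rho_{ij}|\nu-\xi|$. By \eqref{cal3}, the fourth is bounded by $C\rho_{ij}^2$. In view of \eqref{coer}, the whole expression is at most $C(1-\xi\cdot\nu)$. We apply Gronwall's inequality for each $y$ and integrate.
\end{proof}

\subsection{The size of the junction set}

We detect the junctions by the $2\times2$ minors of a mollified field, much as vortices are detected by Jacobians in Ginzburg--Landau theory \cite{JS}. The calibration gives these minors a sign, up to errors that are quadratic in the tilt.

\begin{proof}[Proof of Proposition~\ref{prop:junction}]
Let $R:=\lambda h$, and take $h_0$ so small that $3R\leq c_0\sqrt h$. The letters $e,e'$ denote pairs $(i,j)$ with $i<j$. We write $e\sim e'$ if they have exactly one index in common. Fix $\varphi\in C_c^\infty(B_3(0))$ with $\varphi\geq0$, $\int\varphi=1$, and $\varphi>0$ on $\overline{B_2(0)}$. Set $\varphi_R=R^{-d}\varphi(\cdot/R)$ and
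\[
m_e:=\varphi_R*(\Hd|_{S_e}),\qquad m:=\sum_em_e.
\]
Then $\int m\dx=E[\chi]\leq C$. Moreover, $m\leq C/h$ by Proposition~\ref{prop:reg}(ii).

\emph{Step 1: A lower bound on $\mathcal J_\lambda$.} Let $x\in\mathcal J_\lambda$. By Proposition~\ref{prop:reg}(i), three phases $i_1,i_2,i_3$ each have volume at least $c_0R^d$ in $B_{2R}(x)$. Call a pair $e$ heavy if $\Hd(S_e\cap B_{2R}(x))\geq\gamma R^{d-1}$. Let $J$ consist of $i_1$ and of all indices joined to $i_1$ by a chain of heavy pairs. The set $\bigcup_{j\in J}A_j$ has perimeter at most $N^2\gamma R^{d-1}$ in $B_{2R}(x)$. For small $\gamma=\gamma(d,N)$, the relative isoperimetric inequality thus forces $i_2,i_3\in J$. A connected graph with at least three vertices has two edges with a common vertex. Hence
\begin{equation}\label{lower}
\sum_{e\sim e'}m_em_{e'}\geq ch^{-2}\qquad\text{on }\mathcal J_\lambda.
\end{equation}

\emph{Step 2: The null Lagrangian.} Let $Q(M):=(\tr M)^2-\tr(M^2)$. Every compactly supported $C^1$ vector field $Z$ satisfies $\int Q(\nabla Z)\dx=0$. We choose $Z:=\sum_i(\varphi_R*\chi_i)\,\xi_i(\cdot,t)$. Then $\nabla Z=-M+\sum_i(\varphi_R*\chi_i)\nabla\xi_i$, where
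\[
M(x):=\sum_e\int_{S_e}\varphi_R(x-y)\,\xi_e(x)\otimes\nu_e(y)\dd\Hd(y).
\]
The field $\nabla Z+M$ is bounded and supported in a fixed compact set, and $|M|\leq m$. Therefore
\begin{equation}\label{null}
\int Q(M)\dx\leq C\int m\dx+C\leq C.
\end{equation}
Recall that $\langle a\wedge b,a'\wedge b'\rangle=(a\cdot a')(b\cdot b')-(a\cdot b')(b\cdot a')$. With this notation,
\[
Q(M(x))=\sum_{e,e'}\int_{S_e}\int_{S_{e'}}\varphi_R(x-y)\varphi_R(x-y')\,\langle w,w'\rangle\dd\Hd(y')\dd\Hd(y),
\]
where $w:=\xi_e(x)\wedge\xi_{e'}(x)$ and $w':=\nu_e(y)\wedge\nu_{e'}(y')$.

\emph{Step 3: The sign of the integrand.} Let $\delta:=|\nu_e(y)-\xi_e(x)|$ and $\delta':=|\nu_{e'}(y')-\xi_{e'}(x)|$. Then $|w-w'|\leq\delta+\delta'$, and so
\[
\langle w,w'\rangle\geq\tfrac12|w|^2-\tfrac12|w-w'|^2\geq\tfrac12|w|^2-\delta^2-\delta'^2 .
\]
For $e\sim e'$ we claim that
\[
|\xi_e\wedge\xi_{e'}|^2+(1-|\xi_e|)^2+(1-|\xi_{e'}|)^2\geq c\qquad\text{on }\R^d\times[0,T].
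\]
The left-hand side is continuous and equals $2$ outside a compact set. Where its last two terms vanish, \eqref{cal1} shows that we are on $\bar I_e\cap\bar I_{e'}$. There the first term equals $\frac34$ by \eqref{herring}. This proves the claim.

We have $1-|\xi_e(x)|\leq\delta$. For $|x-y|\leq3R$, \eqref{coer} gives $\delta^2\leq C(q(y)+h^2)$. The same bounds hold for $\delta'$. Altogether,
\[
\langle w,w'\rangle\geq c\,\mathbf 1_{\{e\sim e'\}}-C\big(q(y)+q(y')+h^2\big).
\]
It follows that
\[
Q(M)\geq c\sum_{e\sim e'}m_em_{e'}-Cm\;\varphi_R*\big((q+h^2)\mu\big).
\]
We integrate this inequality and use \eqref{lower}, \eqref{null}, and $m\leq C/h$. The result is $h^{-2}|\mathcal J_\lambda|\leq C+Ch^{-1}E[\chi|\xi(t)]$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a calibration by Proposition~\ref{prop:cal}. Iterating Theorem~\ref{thm:step} gives
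\begin{equation}\label{Eh}
E[\chi^n|\xi(t_n)]+F[\chi^n,t_n]\leq Ch\qquad\text{whenever }t_n\leq T.
\end{equation}
By \eqref{weights} and the regularity of $\bar\chi$, the set $\{|\vartheta_i(\cdot,t_n)|<h^{1/2}\}$ has volume at most $Ch^{1/2}$. Thus
\[
\|\chi_i^n-\bar\chi_i(t_n)\|_{L^1}\leq Ch^{1/2}+h^{-1/2}F[\chi^n,t_n]\leq Ch^{1/2}.
\]
Since $E[\bar\chi(t_n)|\xi(t_n)]=0$, we have
\[
E[\chi^n]-E[\bar\chi(t_n)]=E[\chi^n|\xi(t_n)]+\sum_i\int(\chi_i^n-\bar\chi_i(t_n))\,\nabla\cdot\xi_i(\cdot,t_n)\dx.
\]
This proves \eqref{mainest}. The statement on generalized minimizing movements follows because $t\mapsto\bar\chi(t)$ is continuous in $L^1$.

Now let $d=2$ and $n\geq1$. Denote by $\Gamma^n$ and $\bar\Gamma$ the networks of $\chi^n$ and $\bar\chi(t_n)$. Let $y\in\Gamma^n$, and suppose that $\delta:=\min\{\dist(y,\bar\Gamma),1\}\geq2c_0\sqrt h$. Then all $\rho_{ij}$ are at least $\delta/2$ on $B_{c_0\sqrt h}(y)$. Proposition~\ref{prop:reg}(ii), \eqref{coer}, and \eqref{Eh} give $\delta^2\sqrt h\leq Ch$, that is, $\delta\leq Ch^{1/4}$.

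Conversely, let $x\in\bar\Gamma$, and suppose that $B_\delta(x)\cap\Gamma^n=\emptyset$ for some $\delta\leq1$. Then a single phase of $\chi^n$ fills $B_\delta(x)$. By regularity, $B_\delta(x)$ contains a ball of radius $c\delta$ that lies in a different phase of $\bar\chi(t_n)$. Hence $c\delta^3\leq F[\chi^n,t_n]\leq Ch$, and so $\delta\leq Ch^{1/3}$.
\end{proof}

\section{Regularity of the discrete solutions}

For two phases, the estimates of Proposition~\ref{prop:reg} go back to \cite{ATW,LS}. Density estimates for the multiphase scheme were proved in \cite{BK,BCK}. We include a proof of the form that we need. It uses the familiar device of handing a small region over to its largest neighbor; compare \cite{Leo} and \cite[Chapter~30]{Mag}.

\begin{proof}[Proof of Proposition~\ref{prop:reg}]
In this proof $A_i$, $K_i$, $S_{ij}$, and $\mu$ refer to the minimizer $\chi^n$, while $s_i$ refers to $\chi^{n-1}$. Constants depend only on $d$ and $N$.

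\emph{Step 1: A comparison inequality.} Fix $x\in\R^d$, a set of indices $J$, and an index $k\notin J$. Write $B_r=B_r(x)$, $A_J=\bigcup_{j\in J}A_j$, and $v(r)=|A_J\cap B_r|$. Consider the competitor which assigns $A_J\cap B_r$ to phase $k$. In $B_r$, it removes all interfaces between phases in $J\cup\{k\}$ and preserves the total area of the others. For almost every $r$, it adds the area $\Hd(A_J\cap\partial B_r)=v'(r)$ on $\partial B_r$. So \eqref{minimal} gives, for almost every $r$,
\begin{equation}\label{compare}
\sum_{\substack{j,l\in J\cup\{k\}\\ j<l}}\Hd(S_{jl}\cap B_r)\leq v'(r)+\frac1{2h}\sum_{j\in J}\int_{A_j\cap B_r}(s_k-s_j)\dx.
\end{equation}
For each $r$ we may choose $k\notin J$ such that the left-hand side is at least $\frac1NP(A_J;B_r)$. We will also use the isoperimetric inequality
\begin{equation}\label{iso}
c\,v(r)^{(d-1)/d}\leq P(A_J;B_r)+v'(r).
\end{equation}

\emph{Step 2: We have $s_j\leq C\sqrt h$ on $K_j$.} Let $x\in K_j$, and assume that $s_j(x)>N\theta\sqrt h$ with $\theta\geq4$. Since $\min_ls_l(x)\leq0$, the ordered values $s_l(x)$ have a gap of length at least $\theta\sqrt h$ below $s_j(x)$. Let $J$ be the set of indices above this gap. Then $j\in J$, and for $l\in J$ and $k\notin J$ we have $s_l-s_k\geq\frac\theta2\sqrt h$ on $B_{\sqrt h}$. By \eqref{compare},
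\[
\frac1NP(A_J;B_r)+\frac{\theta}{4\sqrt h}\,v(r)\leq v'(r)\qquad\text{for almost every }r<\sqrt h.
\]
Note that $v(r)>0$ for all $r>0$. With \eqref{iso}, the first term yields $(v^{1/d})'\geq c$, and hence $v(\sqrt h/2)\geq ch^{d/2}$. The second term yields $v(\sqrt h)\geq e^{\theta/8}v(\sqrt h/2)$. As $v(\sqrt h)\leq Ch^{d/2}$, this is impossible for large $\theta$.

\emph{Step 3: Conclusion.} If $B_{\sqrt h}(x)$ meets only one support, there is nothing to prove. Suppose that it meets $K_j$ and $K_k$, where $j\neq k$. By Step~2, $s_j$ and $s_k$ are at most $C\sqrt h$ on this ball. Since $s_j+s_k\geq0$, it follows that
\begin{equation}\label{Lambda}
\frac1{2h}|s_j-s_k|\leq\Lambda:=Ch^{-1/2}\qquad\text{on }B_{\sqrt h}(x).
\end{equation}
Together with \eqref{minimal}, this proves (iii).

For (i), we use \eqref{compare} with $J=\{i\}$. The index $k$ may be chosen among the phases present in $B_{\sqrt h}(x)$, so that $P(A_i;B_r)\leq N(v'+\Lambda v)$. We insert this into \eqref{iso}. For $r\leq c\sqrt h$, the term $\Lambda v\leq C\Lambda r\,v^{(d-1)/d}$ can be absorbed. We obtain $(v^{1/d})'\geq c$, which gives (i).

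The lower bound in (ii) follows from (i) and the relative isoperimetric inequality. For the upper bound, let $k$ be a phase present in $B_{\sqrt h}(x)$, and let $J$ contain all other indices. Then \eqref{compare} and \eqref{Lambda} give $\mu(B_r)\leq v'+\Lambda v\leq Cr^{d-1}$ for almost every $r<\sqrt h$. By monotonicity, the bound holds for all such $r$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flat}]
We may assume that $R=1$, $y=0$, and $\nu_0=e_d$. Write $D_\varrho$ for the ball of radius $\varrho$ in $\R^{d-1}$. The small excess regularity theorem for $\Lambda$-minimizers \cite[Theorem~26.3]{Mag} provides $\varepsilon_0,\varrho>0$, depending only on $d$, with the following property. If $\beta\leq\varepsilon_0$, then in the cylinder $D_\varrho\times(-\varrho,\varrho)\subset B_1(0)$ the set $A$ is the subgraph of a $1$-Lipschitz function $u$ with $u(0)=0$.

On the graph we have $|\nabla u|\leq C|\nu_A-e_d|$, and so $\|\nabla u\|_{L^2(D_\varrho)}\leq C\beta$. Comparison with the subgraphs of $u+\tau\phi$, for $\phi\in C_c^\infty(D_\varrho)$, shows that
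\[
\nabla\cdot(a\nabla u)=H\ \text{ weakly in }D_\varrho,\qquad a:=(1+|\nabla u|^2)^{-1/2}\in[\tfrac12,1],\qquad|H|\leq\Lambda\leq\beta.
\]
Let $\bar u$ be the mean of $u$ on $D_\varrho$. We apply the local boundedness estimate for uniformly elliptic equations in divergence form \cite[Theorem~8.17]{GT}, which is elementary if $d-1=1$. With Poincar\'e's inequality it gives
\[
\sup_{D_{\varrho/4}}|u-\bar u|\leq C\big(\|u-\bar u\|_{L^2(D_\varrho)}+\|H\|_{L^\infty}\big)\leq C\beta.
\]
Since $u(0)=0$, the lemma follows with $\kappa=\varrho/4$.
\end{proof}

\section{Construction of a gradient flow calibration}

As in \cite{FHLS,HL}, we extend the three normals at a junction so that they are compatible to first order, and we then interpolate between sectors. Here it will be enough to arrange \eqref{cal1}, since the other conditions follow from it within a suitable class of fields.

\begin{proof}[Proof of Proposition~\ref{prop:cal}]
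Let $\mathcal R$ be the class of finite sums of fields $a(\Phi_t^{-1}(x))\,w(x,t)$, where $a\in C_c^{1,1}(\R^d)$ and $w$ is smooth. Such fields are $C^1$ and have Lipschitz first derivatives.

\emph{Step 1: For $\xi_i\in\mathcal R$, condition \eqref{cal1} implies \eqref{cal2}--\eqref{cal4}.} We may assume that $\bar I_{ij}$ is nonempty. The function $\hat q(x,t):=1-|\xi_{ij}(\Phi_t(x),t)|^2$ is nonnegative and vanishes on $\bar I_{ij}(0)\times[0,T]$. Hence $\nabla\hat q$ vanishes there too, and so do $\partial_t\hat q$ and $\nabla\partial_t\hat q$. By the definition of $\mathcal R$, the function $\partial_t\hat q$ is bounded and of class $C^{1,1}$ in $x$, uniformly in $t$. Taylor's formula now gives \eqref{cal3}.

The expressions in \eqref{cal2} and \eqref{cal4} are bounded and Lipschitz, so it suffices to see that they vanish on $\bar I_{ij}(t)$. There we have $\nabla|\xi_{ij}|^2=0$. Therefore $\nabla\cdot\xi_{ij}=\operatorname{div}_{\bar I_{ij}}\bar\nu_{ij}$, and \eqref{cal4} follows from \eqref{mcf}. Along a trajectory of $B$ in the interface, $\xi_{ij}=\bar\nu_{ij}=\mathbf n/|\mathbf n|$, where $\mathbf n$ solves \eqref{cof}. Differentiating this quotient shows that the expression in \eqref{cal2} vanishes.

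\emph{Step 2: Reduction to a junction.} At each point, \eqref{cal1} is a convex constraint on $(\xi_1,\dots,\xi_N)$. We may thus glue local solutions by a partition of unity of the form $\psi_\alpha(\Phi_t^{-1}(x))$. It suffices to work on sets $\{(\Phi_t(x),t):x\in U,\ t\in[0,T]\}$, where $U$ belongs to a finite open cover of $\R^d$.

On the complement of the interfaces we take all $\xi_i=0$. Let $U$ be a small neighborhood of an interior point of $\bar I_{ij}(0)$, and let $\sigma$ be the signed distance to $\bar I_{ij}(t)$, with $\nabla\sigma=\bar\nu_{ij}$ on the interface. There we take $\xi_i=-\xi_j=\frac12(1-\sigma^2)\nabla\sigma$ and let the other fields vanish.

It remains to treat a small neighborhood $U$ of a junction point of three phases, say $1,2,3$. Let $e$ run through the ordered pairs $12,23,31$. It is enough to find fields $\xi_e$ which satisfy \eqref{cal1} and have sum zero. Indeed, we then set $\xi_1=\frac13(\xi_{12}-\xi_{31})$, and cyclically for $\xi_2$ and $\xi_3$. These fields have the prescribed differences and length at most $\frac23$. Hence \eqref{cal1} holds for all pairs if we put $\xi_l=0$ for $l>3$.

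Composing a chart of the regular partition $\bar\chi(0)$ with $\Phi_t^{-1}$, we obtain coordinates $(z,p)\in\R^{d-2}\times\R^2$ in which $\bar I_e(t)=\{p\in[0,\infty)u_e\}$. The unit vectors $u_e$ form angles of $120^\circ$. Let $\sigma_e$ be the Euclidean signed distance to the extended hypersurface $\{p\in\R u_e\}$, with $\nabla\sigma_e=\bar\nu_e$ on $\bar I_e$. For small $U$, it is smooth and satisfies $|\sigma_e|\leq1$. Moreover,
\begin{equation}\label{rhosigma}
\rho_e+|\sigma_e|\leq C|p|,\qquad\text{and}\qquad\rho_e\leq C|\sigma_e|\ \text{ where }p\cdot u_e\geq0.
\end{equation}

\emph{Step 3: Compatible extensions of the normals.} Define
\[
W:=\sum_e\nabla^2\sigma_e,\qquad a_e:=-\tfrac43(\Id-\nabla\sigma_e\otimes\nabla\sigma_e)W\nabla\sigma_e,\qquad\eta_e:=\frac{\nabla\sigma_e+\sigma_ea_e}{\sqrt{1+\sigma_e^2|a_e|^2}}.
\]
The fields $\eta_e$ are smooth, have unit length, and equal $\bar\nu_e$ on $\bar I_e$. We claim that
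\begin{equation}\label{jet}
\Sigma:=\sum_e\eta_e=O(|p|^2).
\end{equation}
On the junction $\{p=0\}$ we have $\Sigma=0$ by \eqref{herring}, and $\nabla\Sigma=W+\sum_ea_e\otimes\bar\nu_e$. Differentiating \eqref{herring} along the junction shows that $W$ annihilates its tangent space. Being symmetric, $W$ is therefore an endomorphism of the plane spanned by the $\bar\nu_e$. By \eqref{mcf} and \eqref{herring}, its trace is $-B\cdot\sum_e\bar\nu_e=0$. For a trace-free symmetric $W$ and three unit vectors at angles of $120^\circ$ in a plane, we have
\[
\sum_eW\bar\nu_e\otimes\bar\nu_e=\tfrac32W,\qquad\sum_e(\bar\nu_e\cdot W\bar\nu_e)\,\bar\nu_e\otimes\bar\nu_e=\tfrac34W.
\]
(It suffices to check this for $W=\operatorname{diag}(1,-1)$.) Hence $\sum_ea_e\otimes\bar\nu_e=-W$, so that $\nabla\Sigma=0$ on the junction. This proves \eqref{jet}.

\emph{Step 4: One triple of fields for each sector.} Let $(e,e',e'')$ be a cyclic ordering of the three pairs. For a large constant $\theta$, define
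\begin{align*}
\xi^e_e&:=(1-\sigma_e^2)\eta_e,\\
\xi^e_{e'}&:=-\tfrac12\xi^e_e+\tfrac12(1-\theta|p|^2)(\eta_{e'}-\eta_{e''}),\\
\xi^e_{e''}&:=-\tfrac12\xi^e_e-\tfrac12(1-\theta|p|^2)(\eta_{e'}-\eta_{e''}).
\end{align*}
These three smooth fields have sum zero. By \eqref{jet} and \eqref{rhosigma}, they differ from $\eta_e$, $\eta_{e'}$, $\eta_{e''}$ by $O(|p|^2)$. Since the $\eta$'s have unit length, \eqref{jet} also gives
\begin{align*}
\eta_e\cdot(\eta_{e'}-\eta_{e''})&=\Sigma\cdot(\eta_{e'}-\eta_{e''})=O(|p|^2),\\
|\eta_{e'}-\eta_{e''}|^2&=4-|\Sigma-\eta_e|^2=3+O(|p|^2).
\end{align*}
Where $\theta|p|^2\leq1$, it follows that
\[
\max\big\{|\xi^e_{e'}|^2,|\xi^e_{e''}|^2\big\}\leq\tfrac14+\tfrac34(1-\theta|p|^2)+C|p|^2,
\]
with $C$ independent of $\theta$. We fix $\theta$ so large that the right-hand side is at most $1-|p|^2$, and then shrink $U$ so that $\theta|p|^2\leq1$. By \eqref{rhosigma}, all three fields now satisfy the length bound in \eqref{cal1} on the set $\{p\cdot u_e\geq0\}$.

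\emph{Step 5: Interpolation.} The three open half circles $\{p\cdot u_e>0\}$ cover the unit circle. Let $(\zeta_e)_e$ be a smooth partition of unity subordinate to them, extended to $\R^2\setminus\{0\}$ as $0$-homogeneous functions. Then $\zeta_e(u_e)=1$. For each pair $b\in\{12,23,31\}$ we set
\[
\xi_b:=\sum_e\zeta_e(p)\,\xi^e_b=\eta_b+\sum_e\zeta_e(p)\,(\xi^e_b-\eta_b),
\]
with $\xi_b:=\eta_b$ at $p=0$. These fields have sum zero, and $\xi_b=\bar\nu_b$ on $\bar I_b$. They satisfy the length bound in \eqref{cal1} by convexity.

Finally, each difference $\xi^e_b-\eta_b$ is smooth and of order $|p|^2$. By Taylor's formula, it has the form $\sum_{k,l}p_kp_l\,w_{kl}$ with smooth $w_{kl}$. The functions $\zeta_e(p)p_kp_l$ are of class $C^{1,1}$. After multiplication by the cutoff functions of Step~2, the fields therefore belong to $\mathcal R$, and Step~1 completes the proof.
\end{proof}

\end{document}
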